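# SPANNING DROPS IN A WEDGE ARE SPHERICAL

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study compact embedded hypersurfaces of constant mean curvature in $\mathbf R^{n+1}$ that join the two faces of a wedge of angle $\alpha$, avoid its edge, and meet the faces in constant angles $\gamma_1$ and $\gamma_2$. McCuan and Park showed that such a surface in $\mathbf R^3$ is spherical if it is an annulus. We show that it is always spherical, whatever its topology, its dimension and its contact angles. In particular, none exists unless $\gamma_1+\gamma_2>\pi+\alpha$. The conclusion extends to drops on as many as $n+1$ hyperplanes with independent normals and, in a wedge, to positive constant higher order mean curvatures.

The proof is a reflection argument in which inversion is applied to the parallel surface at distance $1/H$. This operation preserves contact angles and changes the mean curvature by a term of one sign.

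## 1. Introduction

Our aim is to determine all embedded hypersurfaces of constant mean curvature (CMC) that span a wedge and meet its faces in constant contact angles. Following McCuan [10], we call them *spanners*. They model liquid bridges between two inclined plates without gravity. The precise assumptions are given in Definition 4. As in [10], the drop is not assumed to stay inside the wedge.

McCuan proved that no ring-type (annular) spanner exists in $\mathbf R^3$ when $\gamma_1+\gamma_2\le\pi+\alpha$, and he exhibited spherical spanners in the complementary range. He left open both the case of higher topology and the existence of non-spherical spanners in that range. We settle both questions.

**Theorem 1.** *Let $n\ge2$. Every embedded CMC hypersurface in $\mathbf R^{n+1}$ that spans a wedge of angle $\alpha\in(0,\pi)$ with constant contact angles $\gamma_1,\gamma_2\in[0,\pi]$ is a portion of a sphere, and its angles satisfy $\gamma_1+\gamma_2>\pi+\alpha$.*

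Embeddedness is needed, since Wente [13] constructed immersed annular examples with $\gamma_1=\gamma_2=\pi/2$. Theorem 1 is deduced from a more general statement, which also covers a drop joining the three faces of a trihedral angle.

**Theorem 2.** *Let $\mathcal S$ be the free surface of a drop on $m\le n+1$ hyperplanes of $\mathbf R^{n+1}$ with linearly independent normals. If $\mathcal S$ has constant mean curvature, then it is a round sphere from which the hyperplanes cut off $m$ disjoint caps.*

Independence cannot simply be omitted, as the Delaunay bridges between parallel planes show.

The closest earlier results are as follows. Park [11] proved that every ring-type spanner in $\mathbf R^3$ is spherical. For arbitrary topology, non-existence was known when $\gamma_1,\gamma_2\le\pi/2$ in $\mathbf R^3$ (McCuan, see [10]; also López [9] for right angles). Jia, Wang, Xia and Zhang [8] used a Heintze–Karcher inequality to prove non-existence in every dimension when

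$$|\pi-\gamma_1-\gamma_2|\le\alpha\le\pi-|\gamma_1-\gamma_2|. \tag{1}$$

These results for arbitrary topology do not reach the range $\gamma_1+\gamma_2>\pi+\alpha$, where spanners actually occur. In that range Choe and Koiso [6] obtained rigidity under a stability hypothesis, and they posed the problem of excluding embedded surfaces of positive genus. The case $m=1$ of Theorem 2 goes back to Wente [14].

We do not treat drops that reach an edge. In a wedge, however, a smooth compact embedded CMC hypersurface with constant contact angles in $(0,\pi)$ that meets the edge is known to be spherical [8, Theorem 1.7]. Together with Theorem 2, this completes Alexandrov's theorem for the wedge.

Our method also applies to the normalized elementary symmetric functions $H_k$ of the principal curvatures. For these, non-existence is proved in [8] when the inequalities (1) are strict.

**Theorem 3.** *Let $m\le n$, $2\le k\le n$, and $0<\gamma_j<\pi$. The conclusion of Theorem 2 holds if $H_k$, rather than the mean curvature, is a positive constant.*

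The proof follows the plan of McCuan's spherical version [10] of Alexandrov reflection [1]. He inverts the surface in spheres centered on the edge. This alters the mean curvature, and it is in controlling the change that he uses the topology. We invert instead the parallel surface $X-\nu/H$, and then pass back by a parallel displacement. The composite is a Lie sphere transformation in the classical sense [5]. The new observation is formula (7), which shows that it never increases the mean curvature of the part being reflected.

Two further ideas are borrowed. Parallel surfaces adapted to the contact angles appear in [6] and [8]. To locate the first touching point we use a function of two points, in the spirit of Andrews [2] and Brendle [3].

The reflection is described in §2, and the theorems are proved in §§3 and 4. The analysis of touching points is deferred to Appendix A.

## 2. Reflection of Spanning Drops

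Let $n\ge2$, and let $\Pi_1,\dots,\Pi_m$, $m\ge1$, be hyperplanes of $\mathbf R^{n+1}$ with linearly independent unit normals $N_1,\dots,N_m$.

**Definition 4.** A *drop* is a bounded connected open set $\mathcal D$ with the following properties.

**A1.** $\partial\mathcal D=\mathcal S\cup B_1\cup\dots\cup B_m$. The *free surface* $\mathcal S$ is a compact connected embedded hypersurface, smooth up to its boundary, with $\mathcal D$ on one side. The *wetted region* $B_j$ is a nonempty bounded open subset of $\Pi_j$ with smooth boundary $\beta_j$. The closures $\bar B_j$ are disjoint, $\bar B_j\cap\mathcal S=\beta_j$, and $\partial\mathcal S=\bigcup\beta_j$.

**A2.** Near $\bar B_j$, the set $\mathcal D$ lies on the side of $\Pi_j$ opposite to $N_j$.

**A3.** The outward unit normal $\nu$ of $\mathcal S$ satisfies $\nu\cdot N_j=-\cos\gamma_j$ on $\beta_j$, for a constant $\gamma_j\in[0,\pi]$.

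We say that $\mathcal S$ *spans a wedge* if $m=2$ and $\bar B_1,\bar B_2$ lie in the two open faces of the wedge.

NOTE: The $B_j$ need not be connected or simply connected.

We write $A=d\nu$ for the shape operator, $\kappa_i$ for its eigenvalues, and $H$ for their average. Along $\beta_j$, let $\mu$ be the outward conormal of $\mathcal S$, and let $\eta$ be the outward normal of $B_j$ in $\Pi_j$. We begin with the familiar balancing formula (cf. [6]).

**Lemma 5.** *If $H$ is constant, then $nH|B_j|=\sin\gamma_j\,|\beta_j|$ for each $j$. Moreover, $H>0$ and $0<\gamma_j<\pi$.*

PROOF: On $\beta_j$ we have $\mu\cdot N_j=\sin\gamma_j$ by A2 and A3. The rest of $\mu$ is a locally constant multiple of $\eta$, and $\eta$ integrates to zero over each component of $\beta_j$. Integrating $\Delta X=-nH\nu$ therefore gives

$$\sum_j\sin\gamma_j\,|\beta_j|\,N_j=-nH\int_{\mathcal S}\nu=nH\sum_j|B_j|\,N_j .$$

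The formula follows by independence.

Suppose $\sin\gamma_j=0$. Then $H=0$, so the signed distance to $\Pi_j$ is harmonic on $\mathcal S$. It has one sign near $\beta_j$ and vanishes with its gradient on $\beta_j$. Hopf's lemma and analyticity give $\mathcal S\subset\Pi_j$, so that $\partial\mathcal D\subset\bigcup\Pi_i$. This is impossible, because every component of the complement of $\bigcup\Pi_i$ is unbounded. Hence $\sin\gamma_j>0$ and $H>0$. ∎

We scale so that $H=1$. Since the $N_j$ are independent, we may place the origin so that

$$\Pi_j=\{\ell_j=0\},\qquad \ell_j(X)\equiv X\cdot N_j+\cos\gamma_j .$$

Thus the origin is in general not on the edge. It is chosen so that the unit sphere meets each $\Pi_j$ in the angle $\gamma_j$.

Since $\mathcal S$ is transverse to the planes, the drop has the following *local description*. Let $\phi$ be a local defining function for a smooth extension of $\mathcal S$, with gradient $\nu$ on $\mathcal S$. Then $\bar{\mathcal D}$ is given by

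- $\phi\le0$ near a point of $\operatorname{int}\mathcal S$;
- $\ell_j\le0$ near a point of $B_j$;
- both inequalities near a point of $\beta_j$.

On $\beta_j$ we have

$$\nu=\sin\gamma_j\,\eta-\cos\gamma_j\,N_j,\qquad \mu=\cos\gamma_j\,\eta+\sin\gamma_j\,N_j. \tag{2}$$

Set $q(X)=|X|^2-1$, and define on $\mathcal S$

$$C=X-\nu,\qquad u=X\cdot\nu-1,\qquad T=dC=I-A.$$

The eigenvalues of $T$ are $b_i=1-\kappa_i$. Note that $u=C\cdot\nu$ and

$$q=|C|^2+2u,\qquad\qquad C\cdot N_j=0\ \text{ on }\beta_j. \tag{3}$$

Fix $r>0$. At points of $\mathcal S$ with $q>0$ we have $C\neq0$, and we put

$$\sigma=\frac r{|C|^2},\qquad\tau=\frac{q-r}{|C|^2},\qquad Rv=v-\frac{2\,v\cdot C}{|C|^2}\,C .$$

The *reflection* is defined by

$$\hat C=\sigma C,\qquad\hat\nu=R\nu,\qquad\hat X=\hat C+\hat\nu=X-\tau C. \tag{4}$$

The last equality follows from

$$\sigma+\tau=1+2u/|C|^2. \tag{5}$$

The reflection fixes the points with $q=r$. We shall apply it to the part of $\mathcal S$ where $q\ge r$, that is, where $\tau\ge0$.

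**Lemma 6.** *We have $d\hat X=R(I-\tau T)$. Suppose that $I-\tau T$ is positive definite at $X$.*

**(i)** *A neighborhood of $X$ is mapped diffeomorphically onto a hypersurface $\hat{\mathcal S}$ with unit normal $\hat\nu$ and principal curvatures $\hat\kappa_i$ given by*

$$1-\hat\kappa_i=\frac{\sigma b_i}{1-\tau b_i}. \tag{6}$$

**(ii)** *If $X\in\beta_j$, then $\hat{\mathcal S}$ lies in $\{\ell_j\le0\}$. It meets $\Pi_j$ transversally along the image of $\beta_j$, where $\hat\nu\cdot N_j=-\cos\gamma_j$.*

**(iii)** *The mean curvature of $\hat{\mathcal S}$ is*

$$\hat H=1-\frac{\sigma\tau}{n}\sum_i\frac{b_i^2}{1-\tau b_i}. \tag{7}$$

PROOF: Differentiating the inversion gives $d\hat C=\sigma RT$. Since $\hat\nu=\nu-2uC/|C|^2$ and $du=C\cdot d\nu$, we get from (5)

$$d\hat\nu=RA-\frac{2u}{|C|^2}RT=R\big(I-(\sigma+\tau)T\big).$$

Adding, we obtain $d\hat X=R(I-\tau T)$, whose range is orthogonal to $\hat\nu$. The shape operator of $\hat{\mathcal S}$ satisfies $(I-\hat A)\,d\hat X=d\hat C$, and this yields (6).

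On $\beta_j$ we have $C\cdot N_j=0$. Hence $RN_j=N_j$, $\ell_j(\hat X)=0$ and $\hat\nu\cdot N_j=\nu\cdot N_j$. The derivative of $\ell_j(\hat X)$ in the direction $\mu$ is $\sin\gamma_j\ \mu\cdot(I-\tau T)\mu>0$. This proves (ii).

For (iii), sum (6) using $b/(1-\tau b)=b+\tau b^2/(1-\tau b)$ and $\sum b_i=0$. ∎

The reflected surface may develop singularities far from any touching point, so we control the procedure by the symmetric function

$$Z_r(X,Y)=(q(X)-r)(q(Y)-r)+r|X-Y|^2=r^2-2r(X\cdot Y-1)+q(X)q(Y).$$

If $q(X)>r$ and $\lambda=r/q(X)$, then

$$Z_r(X,Y)=q(X)\big(|Y-\lambda X|^2-(1-\lambda)^2\big).$$

Thus $K_r(X)\equiv\{Y:Z_r(X,Y)\le0\}$ is a closed ball. It is the image of the unit ball under the homothety with center $X$ and ratio $1-\lambda$. Since $X-\hat\nu=qC/|C|^2$ for $X\in\mathcal S$, we have

$$\hat X=\lambda X+(1-\lambda)\hat\nu\in\partial K_r(X). \tag{8}$$

A *chord* is a pair of distinct points $X,Y\in\mathcal S$ with $[X,Y]\subset\bar{\mathcal D}$. We call $r>0$ *free* if both of the following hold.

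**NT1.** $u>0$ at every point of $\mathcal S$ with $q\ge r$.

**NT2.** $Z_r(X,Y)>0$ for every chord.

Every $r>\max_{\mathcal S}q$ is free. Let $r_1\ge0$ be the infimum of those $r>0$ such that all larger values are free. Then

$$u>0\quad\text{wherever}\quad q>r_1. \tag{9}$$

**Theorem 7.** *Suppose $r_1>0$, and take $r=r_1$. There are points $X,Y\in\mathcal S$ such that one of the following holds.*

**T1.** *$q(X)>r$.*

**T2.** *$q(X)=r$, $u(X)=0$, and $Y=X$.*

*In either case $Y=\hat X$, $\nu(Y)=\hat\nu(X)$, and $I-\tau T$ is positive definite at $X$. For each $j$, $X\in\beta_j$ if and only if $Y\in\beta_j$. Finally, $\hat X'\in\bar{\mathcal D}$ for all $X'\in\mathcal S$ near $X$ with $q(X')\ge r$.*

PROOF: See Appendix A.

## 3. Spanners of Arbitrary Topology

All touching points are handled by one comparison lemma. Its corner case takes the place of Serrin's lemma [12].

**Lemma 8.** *Let $U$ be a neighborhood of $0$ in $\mathbf R^n$ or in $\{x_n\ge0\}$. Let $G$ be either $U$ or $U\cap\{t\ge0\}$, where $t$ is smooth, $t(0)=0$, and $Dt(0)$ is a positive multiple of $e_1$. Let $L=\sum a_{il}D_iD_l+\sum c_iD_i$ be uniformly elliptic with bounded coefficients, and let $w\in C^2(G)$ satisfy*

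$$w\ge0,\qquad Lw\le0,\qquad w(0)=0,\qquad Dw(0)=0.$$

*In the half space case, assume also that $\xi\cdot Dw=0$ on $x_n=0$, where $\xi$ is Lipschitz and $\xi(0)$ is a positive multiple of $e_n$. Then $w\equiv0$ near $0$.*

PROOF: See Appendix A.

**Theorem 9.** *If $r_1>0$, then $C$ is constant on $\mathcal S$.*

PROOF: Take $X$ and $Y$ from Theorem 7. Let $V=\nu(Y)$ if $Y\in\operatorname{int}\mathcal S$, and let $V=\eta(Y)$ if $Y\in\beta_j$. Choose Euclidean coordinates $(x,z)$ centered at $Y$ with the $z$-axis along $V$. In the boundary case take $x_n=-\ell_j$.

By Lemma 6, $\mathcal S$ and $\hat{\mathcal S}$ are the graphs of smooth functions $f$ and $\hat f$ over a neighborhood $U$ of $0$ in $\mathbf R^n$ or in $\{x_n\ge0\}$. The drop lies below the graph of $f$. Let $G\subset U$ be the projection of the reflected points $\hat X'$ with $q(X')\ge r$.

In case T1 we have $G=U$. In case T2, the vector $C(X)$ is orthogonal to $\nu$, and also to $N_j$ if $X\in\beta_j$. We may therefore take $e_1=-C/|C|$. The function $t(x)=r-q(x,f(x))$ then has $Dt(0)=2|C|e_1$. The reflection fixes $\{q=r\}$ pointwise, and its differential $R$ at $X$ reverses $e_1$. Hence $G=U\cap\{t\ge0\}$ near $0$.

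By Theorem 7, the function $w=f-\hat f$ is nonnegative on $G$ and vanishes with its gradient at $0$. Put

$$F(p)=\frac p{\sqrt{1+|p|^2}},\qquad a=\int_0^1DF(D\hat f+sDw)\,ds .$$

The matrix $a$ is smooth, symmetric and positive definite, and $F(Df)-F(D\hat f)=a\,Dw$. Since $\tau\ge0$ over $G$, formula (7) gives

$$\operatorname{div}(a\,Dw)=n(\hat H-1)\le0 .$$

In the boundary case, the contact angle conditions read $F(Df)\cdot e_n=F(D\hat f)\cdot e_n=-\cos\gamma_j$. Thus $\xi\cdot Dw=0$ on $x_n=0$, where $\xi=ae_n$. By (2), $Df(0)=D\hat f(0)$ is a multiple of $e_n$, so $\xi(0)$ is a positive multiple of $e_n$.

Lemma 8 now gives $w\equiv0$ near $0$ in $G$. Therefore $\hat H=1$ on an open set where $\tau>0$, and (7) shows that $dC=T=0$ there. Since $\operatorname{int}\mathcal S$ is connected and real analytic, $C$ is constant. ∎

To exclude the possibility that the procedure never stops, we use a form of Minkowski's formula (cf. [8]).

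**Lemma 10.** *$\Delta q=-2nu$ on $\mathcal S$, and $\int_{\mathcal S}u=0$.*

PROOF: The first statement is the identity $\Delta q=2n(1-H\,X\cdot\nu)$. On $\beta_j$ we have $X\cdot N_j=-\cos\gamma_j$, and $\int_{\beta_j}X\cdot\eta=n|B_j|$. By (2) and Lemma 5,

$$-n\int_{\mathcal S}u=\int_{\partial\mathcal S}X\cdot\mu=\sum_j\cos\gamma_j\big(n|B_j|-\sin\gamma_j|\beta_j|\big)=0.\qquad∎$$

PROOF of Theorem 2: We first show that $C$ is constant. By Theorem 9 we may assume $r_1=0$, so that $u>0$ wherever $q>0$.

If $q\le0$ on $\mathcal S$, then $u\le0$ by (3). Lemma 10 gives $u\equiv0$, and then $|C|^2=q\le0$. Thus $C\equiv0$.

Suppose instead that $q>0$ somewhere. By Lemma 10, $q$ is not positive on all of $\operatorname{int}\mathcal S$. Hence there is a small coordinate ball in $\operatorname{int}\mathcal S$ on which $q>0$ and whose boundary contains an interior point $X$ with $q(X)=0$. By continuity $u(X)\ge0$, so (3) gives $C(X)=0$. Then $X=\nu$, and $\nabla q(X)=0$. But $\Delta q<0$ on the ball, which contradicts Hopf's lemma.

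Thus $\mathcal S$ lies on the unit sphere with center $C$, and $C\cdot N_j=0$ for all $j$. Each $\beta_j$ is a closed hypersurface of $\Pi_j$ contained in the connected $(n-1)$-sphere cut out by $\Pi_j$, so it is that whole sphere. By A2 and connectedness, $\mathcal S\setminus\beta_j$ lies in $\{\ell_j<0\}$. It follows that the closed caps $\{\ell_j\ge0\}$ of the sphere are disjoint. Their complement is connected, and $\operatorname{int}\mathcal S$ is open and closed in it. ∎

PROOF of Theorem 1: By Theorem 2, $\mathcal S$ is spherical, $\beta_2\subset\{\ell_1<0\}$, and $\beta_1\subset\{\ell_2<0\}$. So $N_1$ and $N_2$ are the outward normals of the wedge, and the angle between them is $\pi-\alpha$. The cap cut off by $\Pi_j$ has axis $N_j$ and angular radius $\pi-\gamma_j$. As the two caps are disjoint,

$$(\pi-\gamma_1)+(\pi-\gamma_2)<\pi-\alpha .\qquad∎$$

## 4. Higher Order Mean Curvatures

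Let $\Gamma_k$ be the component of $\{H_k>0\}\subset\mathbf R^n$ containing $\mathbf 1=(1,\dots,1)$. We use the following standard facts; see [4]. The symmetric matrices with eigenvalues in $\Gamma_k$ form a convex cone. This cone is stable under the addition of nonnegative matrices, and on it $H_k$ has positive definite derivative. Also, if $\kappa\in\Gamma_k$ and $H_k(\kappa)=1$, with $k\ge2$, then the Newton–Maclaurin inequalities give

$$H_{k-1}\ge1,\qquad H_{k+1}\le H_1,\qquad H_1>1\ \text{ unless }\kappa=\mathbf 1.$$

(We set $H_{n+1}=0$.) The next lemma replaces (7).

**Lemma 11.** *Let $\kappa\in\Gamma_k$, $H_k(\kappa)=1$, and $\kappa\ne\mathbf 1$. Let $\sigma,\tau>0$ satisfy $\sigma+\tau\ge1$ and $1-\tau b_i>0$ for all $i$. If the vector $\hat\kappa$ given by (6) lies in $\Gamma_k$, then $H_k(\hat\kappa)<1$.*

PROOF: Put $c=(\sigma-1)/\tau\ge-1$ and $\theta(s)=\int_0^se^{cs'}ds'$, so that $e^{cs}=1+c\theta$. Since $1+c\tau=\sigma>0$, there is an $s_0>0$ with $\theta(s_0)=\tau$ and $e^{cs_0}=\sigma$. The path

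$$1-\kappa_i(s)=\frac{e^{cs}b_i}{1-\theta(s)b_i},\qquad0\le s\le s_0,$$

joins $\kappa$ to $\hat\kappa$, avoids $\mathbf 1$, and satisfies

$$\dot\kappa_i=-\kappa_i(\kappa_i-1)+(c+1)(\kappa_i-1).$$

Recall that, with $\partial_i=\partial/\partial\kappa_i$,

$$\sum\partial_iH_k=kH_{k-1},\qquad\sum\kappa_i\partial_iH_k=kH_k,\qquad\sum\kappa_i^2\partial_iH_k=nH_1H_k-(n-k)H_{k+1}.$$

Whenever the path is on the boundary of the closed set $\Gamma_k\cap\{H_k\ge1\}$, we therefore have

$$\frac{d}{ds}H_k=-\big(nH_1-(n-k)H_{k+1}-k\big)+(c+1)k(1-H_{k-1})\le-k(H_1-1)<0 .$$

So the path leaves this set at once and cannot return. ∎

PROOF of Theorem 3: Scale so that $H_k=1$, and choose the origin as in §2. A point of $\bar{\mathcal D}$ farthest from the origin lies on $\mathcal S$. If it is an interior point, then $A>0$ there. If it lies on $\beta_j$, then $\beta_j$ is strictly convex there, and (2) shows that $A$ is positive on the tangent space of $\beta_j$. In either case $n-1$ principal curvatures are positive. Raising the remaining one does not decrease $H_k$, so $\kappa\in\Gamma_k$ at this point. By connectedness, $\kappa\in\Gamma_k$ everywhere. In particular $H>0$.

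Parts (i) and (ii) of Lemma 6 use no curvature equation, and the proof of Theorem 7 uses only $H>0$. These results therefore remain valid.

Since $m\le n$, there is a unit vector $e$ orthogonal to all the $N_j$. The function $\nu\cdot e$ does not vanish identically, because $\int_{\mathcal S}(X\cdot e)(\nu\cdot e)=|\mathcal D|$. Moving the origin far in the direction $e$ or $-e$, we arrange that $q>0$ and $u<0$ at some point. Then $r_1>0$ by (9).

Now repeat the proof of Theorem 9. In case T1 we have $D^2w(0)\ge0$, so $\hat A\ge A$ at $Y$. In case T2, $\sigma=1$ and $\tau=0$ at $X$, so $\hat\kappa=\kappa$ there. In both cases $\hat\kappa\in\Gamma_k$ near $Y$. Since $Df(0)=D\hat f(0)$, convexity of the cone shows that, near $0$,

$$H_k(\hat\kappa)-1=Lw$$

for a uniformly elliptic operator $L$ as in Lemma 8. By (5) and (9), $\sigma+\tau\ge1$ over $G$. Lemma 11 then gives $Lw\le0$, with strict inequality at non-umbilic points where $\tau>0$. The boundary condition is unchanged.

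Thus $w\equiv0$ near $0$, and $T=0$ on an open set. As the equation is elliptic and analytic, $C$ is constant. The last paragraph of the proof of Theorem 2 completes the argument. ∎

## Appendix A. Touching Points

We first prove Theorem 7. Throughout, $r=r_1>0$ and $Z=Z_r$. Every $r'>r$ is free, so $Z\ge0$ on chords by continuity.

**Lemma 12.** *The value $r$ is not free.*

PROOF: Suppose that it is. By the definition of $r_1$, there are non-free values $s_i\to r$. By compactness NT1 holds at $s_i$ for large $i$. So there are chords with $Z_{s_i}(X_i,Y_i)\le0$, and we may assume that $X_i\to X$ and $Y_i\to Y$.

If $X\ne Y$, then $(X,Y)$ is a chord violating NT2. Hence $X=Y$, and $Z(X,X)\le0$ gives $q(X)=r$. Now

$$s_i|X_i-Y_i|^2\le(q(X_i)-s_i)(s_i-q(Y_i))\le\tfrac14\big((X_i+Y_i)\cdot(X_i-Y_i)\big)^2 .$$

Divide by $|X_i-Y_i|^2$ and pass to a subsequence. For some unit vector $e$ tangent to $\mathcal S$ at $X$, we obtain

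$$r\le(X\cdot e)^2\le|X|^2-(X\cdot\nu)^2=r+1-(1+u)^2 .$$

This contradicts $u(X)>0$. ∎

The next two lemmas allow for drops that cross the planes away from the wetted regions.

**Lemma 13.** *If $W\in\bar B_j$, $Y\in\mathcal S$, and $[W,Y]\subset\bar{\mathcal D}$, then either $\ell_j(Y)<0$ or $Y\in\beta_j$.*

PROOF: Since $\ell_j\le0$ on $\bar{\mathcal D}$ near $W$, we have $\ell_j(Y)\le0$. If equality holds, the segment lies in $\bar{\mathcal D}\cap\Pi_j$. By the local description, $\bar B_j$ is open and closed in this set. Hence $Y\in\bar B_j\cap\mathcal S=\beta_j$. ∎

**Lemma 14.** *Let $X\in\mathcal S$, $q(X)>r$, and $W\in K_r(X)$. Suppose that $\ell_j(W)\le0$ for every $j$ such that $[X,W]$ meets $\bar B_j$. Then $[X,W]\subset\bar{\mathcal D}$.*

PROOF: Write $W=X+(1-\lambda)(p-X)$ with $|p|\le1$. By (9),

$$(W-X)\cdot\nu(X)\le-(1-\lambda)u(X)<0. \tag{10}$$

Let $W_s=X+s(W-X)$, and let $s\in[0,1]$ be maximal with $[X,W_s]\subset\bar{\mathcal D}$. Suppose $s<1$. Then $W_s\in\partial\mathcal D$.

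If $s>0$, the description of the balls by homothety gives $W_s\in K_{r'}(X)$ for some $r'\in(r,q(X))$. Since $r'$ is free, $W_s\notin\mathcal S$. So either $W_s=X$, or $W_s\in B_j$ for some $j$.

Whenever $W_s\in\bar B_j$, the hypothesis gives $\ell_j\le0$ on $[W_s,W]$. If $W_s=X$, the segment enters $\{\phi<0\}$ by (10). In all cases the local description shows that the segment remains in $\bar{\mathcal D}$ beyond $W_s$. This is a contradiction. ∎

PROOF of Theorem 7: By Lemma 12, either NT1 or NT2 fails at $r$.

**STEP 1. Failure of NT1 gives T2.** By (9), there is a point $X$ with $q(X)=r$ and $u(X)\le0$. Suppose $u(X)<0$. Then $X$ is a local maximum of $q$ on $\mathcal S$, again by (9).

If $X\in\operatorname{int}\mathcal S$, then $X=\pm|X|\nu$. Since $u<0$ and $|X|>1$, the sign is negative. But then $\Delta q=2n(1+H|X|)>0$, which is impossible at a maximum.

If $X\in\beta_j$, then $X$ is normal to $\beta_j$, so $X=a\eta-\cos\gamma_jN_j$ for some $a$. With $s=\sin\gamma_j$, we have $r=a^2-s^2>0$ and $u=s(a-s)<0$. Hence $a<-s$. The ray from $X$ in the direction $-\eta$ enters $B_j$ and first returns to $\beta_j$ at a point $X'=a'\eta-\cos\gamma_jN_j$ with $a'<a$. The pair $(X,X')$ is a chord, and

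$$Z_{r'}(X,X')=r'^2-2r'(aa'-s^2)+(a^2-s^2)(a'^2-s^2)$$

vanishes at $r'=(|a'|-s)(|a|+s)>r$. This is impossible, since $r'$ is free.

Therefore $u(X)=0$. At $X$ we then have $\tau=0$, $\hat X=X$ and $\hat\nu=\nu$. We take $Y=X$.

**STEP 2. Failure of NT2 gives a local minimum of $Z$.** There is a chord with $Z(X,Y)=0$. Since $X\ne Y$, we may label its ends so that $q(X)>r>q(Y)$. We claim that $Z\ge0$ near $(X,Y)$ in $\mathcal S\times\mathcal S$.

Suppose that $Z(X',Y')<0$ for a nearby pair, so that $Y'\in K_r(X')$. If $[X',Y']$ meets $\bar B_j$, then so does $[X,Y]$, provided the pair is close enough. For such $j$, Lemma 13 shows that $\ell_j\le0$ on $\mathcal S$ near $Y$. By Lemma 14, $(X',Y')$ is a chord. This contradicts $Z\ge0$ on chords.

**STEP 3. The first derivatives at $X$.** We have $D_XZ=-2(r-q(Y))P$ and $D_YZ=2(q(X)-r)Q$, where

$$P=X+\frac r{r-q(Y)}(Y-X),\qquad Q=Y+\frac r{q(X)-r}(Y-X)=\frac{Y-\lambda X}{1-\lambda}.$$

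The identity

$$|q(X)Y-rX|^2=q(X)Z+(q(X)-r)^2$$

and its symmetric counterpart show that $|P|=|Q|=1$. Using $Z=0$, we also find

$$2(X\cdot P-1)=\frac{r^2-q(X)q(Y)}{r-q(Y)}\ge0 .$$

The inequality holds because $q(X)q(Y)/r$ is the second root of the quadratic $r'\mapsto Z_{r'}(X,Y)$, and no root exceeds $r$.

Write $\nu=\nu(X)$. If $X\in\beta_j$, Step 2 gives $P=a\nu+bN_j$ with $b\ge0$. If $X$ is an interior point, the same holds with $b=0$, and terms containing $b$ below are absent. By (3),

$$a\,u(X)=C\cdot P=X\cdot P-\nu\cdot P\ge0,$$

so $a\ge0$ by (9). For $X\in\beta_j$, Lemma 13 gives

$$(P-\nu)\cdot N_j=\ell_j(P)=\frac r{r-q(Y)}\,\ell_j(Y)\le0 .$$

Consequently

$$(1+a)(1-P\cdot\nu)=(P-\nu)\cdot(P-a\nu)=b\,(P-\nu)\cdot N_j\le0,$$

and so $P=\nu$. If $X\in\beta_j$, it follows that $\ell_j(Y)=0$, and then $Y\in\beta_j$ by Lemma 13.

The equation $P=\nu$ says that $Y=X-hC$ with $h=(r-q(Y))/r>0$. Substituting into $Z=0$ gives $(q(X)-r)rh=rh^2|C|^2$. Thus

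$$\tau=h=\frac{r-q(Y)}r,\qquad Y=\hat X .$$

By (8), $Q=\hat\nu$. In particular, $Q\cdot(Y-X)=-\tau\,\hat\nu\cdot C=\tau u(X)>0$.

**STEP 4. The first derivatives at $Y$.** Write $\nu'=\nu(Y)$. If $Y\in\beta_i$, Step 2 gives $Q=a'\nu'-b'N_i$ with $b'\ge0$. If $Y$ is an interior point, the same holds with $b'=0$.

Since the chord lies in $\bar{\mathcal D}$, we have $\nu'\cdot(Y-X)\ge0$. For $Y\in\beta_i$, Lemma 13 gives $N_i\cdot(Y-X)=-\ell_i(X)\ge0$. Together with $Q\cdot(Y-X)>0$, these inequalities force $a'>0$. Moreover, for $Y\in\beta_i$,

$$(Q-\nu')\cdot N_i=\ell_i(Q)=-\frac r{q(X)-r}\,\ell_i(X)\ge0 .$$

As before,

$$(1+a')(1-Q\cdot\nu')=-b'(Q-\nu')\cdot N_i\le0 .$$

Hence $\nu(Y)=Q=\hat\nu$. If $Y\in\beta_i$, then $\ell_i(X)=0$, and $X\in\beta_i$ by Lemma 13.

**STEP 5. The second derivatives.** By Steps 3 and 4, $(X,Y)$ is a critical point of $Z$ on $\mathcal S\times\mathcal S$, even in the boundary case. Its Hessian is therefore nonnegative on all directions that point weakly inward.

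Let $v\ne0$ be tangent to $\mathcal S$ at $X$. Then $Rv$ is tangent to $\mathcal S$ at $Y$. If $X\in\beta_j$, choose the sign of $v$ so that $v\cdot N_j\le0$. Since $RN_j=N_j$, the direction $(v,sRv)$ points weakly inward for all $s\ge0$.

The second derivative in $X$ alone is

$$2q(Y)|v|^2+2(r-q(Y))\,v\cdot Av=2r\,v\cdot(I-\tau T)v .$$

We have $X\cdot v=C\cdot v$ and $Y\cdot Rv=\hat C\cdot Rv=-\sigma\,C\cdot v$. So the mixed derivative is

$$4(X\cdot v)(Y\cdot Rv)-2r\,v\cdot Rv=-2r|v|^2 .$$

Thus $v\cdot(I-\tau T)v-2s|v|^2+O(s^2)\ge0$ for $s\ge0$. It follows that $I-\tau T$ is positive definite at $X$.

**STEP 6. The reflected points lie in $\bar{\mathcal D}$.** This step applies to both T1 and T2. Let $X'\in\mathcal S$ be near $X$. If $q(X')=r$, then $\hat X'=X'$. If $q(X')>r$, then $\hat X'\in K_r(X')$ by (8).

In the latter case, suppose that $[X',\hat X']$ meets $\bar B_j$. Then so does the possibly degenerate segment $[X,Y]$. By Lemma 13, either $\ell_j(Y)<0$, or $Y\in\beta_j$ and hence $X\in\beta_j$. We obtain $\ell_j(\hat X')\le0$, by continuity in the first case and by Lemma 6(ii) in the second. Lemma 14 now gives $\hat X'\in\bar{\mathcal D}$. ∎

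PROOF of Lemma 8: Unless $0$ is a corner of $G$, the assertion is the strong maximum principle or Hopf's boundary point lemma [7, Theorem 3.5 and Lemma 3.4].

At a corner, take $t$ as a new first coordinate. This preserves the hypotheses, and we may assume that

$$G=\{x_1\ge0,\ x_n\ge0,\ |x|\le\varrho\},\qquad\xi(0)=e_n,\qquad\xi_n>0 .$$

Suppose that $w$ does not vanish identically near $0$. The strong maximum principle gives $w>0$ inside $G$. Hopf's lemma and the condition $\xi\cdot Dw=0$ give $w>0$ on the face $\{x_n=0,\ x_1>0\}$ as well. After reducing $\varrho$, we have $w>0$ on $G\cap\{x_1>0\}$.

Consider the barrier

$$\psi=x_1+Mx_1^{3/2}-|x|^{3/2}+\tfrac12x_n|x|^{1/2}.$$

There are constants $\delta,\Lambda>0$, independent of $M\ge1$, such that for $x_1>0$ and $|x|\le1$,

$$L\psi\ge\delta Mx_1^{-1/2}-\Lambda|x|^{-1/2}-\Lambda M .$$

Fix $M\ge1$ with $\delta M\ge2\Lambda$. On $x_n=0$ we have $\xi\cdot D\psi=\frac12|x|^{1/2}+O(|x|)$. So, after reducing $\varrho$ again,

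$$L\psi>0\ \text{ for }x_1>0,\qquad\xi\cdot D\psi>0\ \text{ for }x_n=0,\ x_1>0 .$$

On $x_1=0$ we have $\psi\le-\frac12|x|^{3/2}$. Hence, for some $\epsilon>0$, the inequality $w\ge\epsilon\psi$ holds on the parts of $\partial G$ where $x_1=0$ or $|x|=\varrho$.

A negative minimum of $w-\epsilon\psi$ cannot occur inside $G$, where $L(w-\epsilon\psi)<0$. Nor can it occur on the remaining face, where $w-\epsilon\psi$ decreases in the inward direction $\xi$. Thus $w\ge\epsilon\psi$ on $G$. Along the $x_1$-axis this gives $D_1w(0)\ge\epsilon$, contradicting $Dw(0)=0$. ∎
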